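# No vacuum formation in radial isentropic gas flows in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a radially symmetric classical solution of the isentropic Euler equations in dimension 2 or 3, with $7/5\le\gamma\le3$, cannot form vacuum in finite time. There is no smallness or sign condition on the data. The centre of symmetry is included, and the bound holds up to the first singular time even if the solution implodes. The statement fails in every dimension $d\ge4$, and in dimension 3 for large $\gamma$: there we construct classical solutions that form vacuum from positive density. We also show that collapsing hollow spheres cannot be blow-up profiles of radial solutions with positive density.

## 1. Introduction

Consider the isentropic Euler equations on $\mathbb R^d$,
$$\partial_t\rho+\operatorname{div}(\rho\mathbf u)=0,\qquad \partial_t(\rho\mathbf u)+\operatorname{div}(\rho\mathbf u\otimes\mathbf u)+\nabla(\rho^\gamma/\gamma)=0 .$$
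The sound speed is $c=\rho^\theta$, where $\theta=(\gamma-1)/2$. A *classical radial solution on $[0,T)$* is a $C^1$ solution on $[0,T)\times\mathbb R^d$ with $\rho=\rho(t,r)>0$ and $\mathbf u=u(t,r)x/r$, where $r=|x|$. Throughout, $T<\infty$, and nothing is assumed as $t\uparrow T$. Our only condition on the data is
$$|u(0,r)|+c(0,r)=o(r)\qquad(r\to\infty).\tag{H}$$

At a first singularity the density could degenerate by tending to $\infty$ or to $0$. The first happens: smooth radial implosions were constructed by Merle, Raphaël, Rodnianski and Szeftel [11], and by Buckmaster, Cao-Labora and Gómez-Serrano [1]. This paper concerns the second possibility.

### Previous results

- In one dimension, G. Chen [3] proved the optimal lower bound $\rho\gtrsim(1+t)^{-1}$ for general classical solutions.
- In radial symmetry, Cai, Chen and Wang [2] and Chen, El-Katri, Hu and Shen [4] proved lower bounds for supersonic expanding waves, $u\ge c/\theta$. This condition cannot hold at the centre of a flow with positive density.
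- Jenssen and Johnson [8] found, partly numerically, continuous self-similar flows that form a point vacuum when $d=3$ and $\gamma$ exceeds about $8.72$.
- Kim [9] constructed, under a non-degeneracy condition, self-similar collapsing hollow spheres that are smooth across the sonic line. That paper asks whether they can arise as blow-up profiles from smooth data, and links the question to vacuum formation.

I know of no density lower bound for general large radial data on a domain containing the centre. As noted in [7], there is no general classification of singularities even for radial isentropic flow.

### New results

**Theorem 1 (no vacuum formation).** *Let $d\in\{2,3\}$ and $7/5\le\gamma\le3$. Every classical radial solution on $[0,T)$ satisfying (H) has*
$$\inf_{0\le t<T,\ r\le R}\rho(t,r)>0\qquad\text{for every }R.$$
*Moreover, there are $r_0,C>0$ such that for $0\le t<T$ and $r\le r_0$,*
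$$-\frac2{\gamma-1}<\frac uc<\frac4{3\gamma-1},\qquad r\,\partial_r\Big(u-\frac c\theta\Big)\le Cc.\tag{1}$$
*If $\rho$, $1/\rho$, $u$, $\rho_r$ and $u_r$ are bounded at $t=0$, then $\inf_{[0,T)\times\mathbb R^d}\rho>0$.*

The range includes diatomic gases, monatomic gases and the shallow water equations.

Call a continuous pair $(\hat u,\hat c)$ on $[R_1,\infty)$, with $R_1>0$, a *hollow-sphere profile* if $\hat c(R_1)=0$ and $\hat u(R_1)<0$. The profiles of [9] are of this kind and have $\gamma<3$.

**Theorem 2 (no hollow spheres).** *Let $d\ge2$ and $1<\gamma\le3$. For every classical radial solution satisfying (H) there is $r_1>0$ such that $u>-c/\theta$ for $0\le t<T$, $r\le r_1$. Consequently, no rescalings $\mu_j\,(u,c)(t_j,\lambda_j\,\cdot)$ with $\mu_j>0$ and $\lambda_j\downarrow0$ converge almost everywhere on $(R_1,\infty)$ to a hollow-sphere profile.*

This answers the question of [9] negatively for radial Euler flows with positive density.

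**Theorem 3 (vacuum formation).** *Suppose that either (a) $d\ge4$ and $\gamma>1$, or (b) $d=3$ and $\gamma$ is sufficiently large. Then there is a classical radial solution satisfying (H), with $\inf\rho(0,\cdot)>0$, such that $\rho(t,0)\to0$ as $t\uparrow T$. In case (a) it can be taken of class $C^k$ for any integer $k<(d-1)/2$.*

Thus the restriction on the dimension in Theorem 1 is sharp, and an upper bound on $\gamma$ is necessary when $d=3$. I do not know whether Theorem 1 holds for $1<\gamma<7/5$ or without symmetry. The examples in Theorem 3 are not claimed to be $C^\infty$.

### Method

We form a scale-invariant quantity $K$ from the gradient of the incoming Riemann invariant. Its equation along incoming characteristics contains no derivative of the other invariant. This cancellation goes back to Lax [10]; see [5] for a version with geometric source terms.

The equation for $K$ has coefficients of size $c/r$, which are unbounded. We control it with a coupled invariant region: an upper bound for $K$ limits the outflow Mach number, and that limit preserves the bound for $K$. Inside this region, a function of $K$ minus the logarithm of the incoming invariant obeys a maximum principle. This gives the lower bound at the centre.

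## 2. Characteristic identities

Until Section 6 we assume $1<\gamma\le3$. Put
$$m=d-1,\qquad n=\frac{3-\gamma}{2(\gamma-1)},\qquad N=n+1 .$$
Then $1/\theta=2n+1$, and $7/5\le\gamma\le3$ means $0\le n\le2$. Let
$$v=\theta u,\qquad W=c+v,\qquad Z=c-v,\qquad \partial_\pm=\partial_t+(u\pm c)\partial_r .$$
We call the integral curves of $\partial_+$ *outgoing* and those of $\partial_-$ *incoming*. The equations become
$$\partial_+W=\partial_-Z=-\frac{mcv}r=-\frac m{4r}(W^2-Z^2),\qquad u-c=nW-NZ.\tag{2}$$
Hence
$$\partial_-v=-cW_r,\qquad \partial_-\log c=-W_r-\frac{mv}r,\qquad \partial_+\log c=Z_r-\frac{mv}r,\tag{3}$$
$$\partial_-Z_r=-(nW_r-NZ_r)Z_r-\frac m{2r}(WW_r-ZZ_r)+\frac{mcv}{r^2}.\tag{4}$$

Equation (4) is valid for $C^1$ solutions. Indeed, if $r(t,\alpha)$ is the incoming flow, then $\partial_\alpha r$ and $\partial_\alpha[Z(t,r(t,\alpha))]$ are $C^1$ in $t$ by the integrated characteristic equations, and $Z_r$ is their quotient.

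For the rest of this section let $d\in\{2,3\}$ and $\delta=3-d$, so that $2/m=1+\delta$. Where $W,Z>0$, define
$$s=\frac vZ>-\frac12,\qquad h=\frac cZ=1+s,\qquad p=-\frac{2N}m\,\frac{rZ_r}Z .$$
Thus $W/Z=1+2s$. Let
$$\Phi(s)=\int_0^s(s-x)(1+x)^{n-2}dx .$$
It satisfies
$$h^n=1+ns+n(n-1)\Phi,\qquad h\Phi'=n\Phi+s,\qquad (n-1)\Phi=\int_1^hx^{n-1}dx-s.\tag{5}$$
Our main quantity is
$$K=h^{-n}\big(p+Ns+N^2\Phi\big)=h^{-n}p+N\int_1^h(2x-1)x^{-n-1}dx.\tag{6}$$
It is continuous and vanishes at $r=0$. Set
$$\begin{aligned}G(p,s)&=-p^2+2\big(Ns-(n-1)s^2\big)p+2Ns(2s^2-1)-\delta\big[(1-2ns)p+2Nsh\big],\\ L(s)&=L_0(s)+\delta(1-2ns),\qquad L_0(s)=1-2Ns-2s^2 .\end{aligned}$$
Then, for $r>0$,
$$\partial_-K=\frac{mZ}{2r}h^{-n}G,\qquad \partial_-\log Z=-\frac{mZ}rsh,\qquad \partial_-\log\frac rZ=-\frac{mZ}{2r}L,\tag{7}$$
$$\partial_+\log Z=-\frac{mc}r\Big(\frac pN+s\Big),\qquad \partial_+\log\frac WZ=\frac{mc}r\Big(\frac pN+\frac{2s^2}{1+2s}\Big).\tag{8}$$

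All but the first identity follow directly from (2). For the first, put $X=rW_r/Z$. Equations (2)–(4) give
$$\begin{aligned}\tfrac rZ\,\partial_-s&=-hX+ms^2h,\\ \tfrac rZ\,\partial_-p&=X\big[N(1+2s)-np\big]+(2ns-1)p-2Nsh+\tfrac m2(p-p^2+2shp).\end{aligned}$$
Since $h^n\,dK=dp+[N(1+2s)-np]\,ds/h$, the terms in $X$ cancel. The remaining terms sum to $\frac m2G$.

## 3. Preliminary bounds and proof of Theorem 2

In this section $d\ge2$ and $1<\gamma\le3$. Constants $C$ may depend on the data and on $T$, but not on $t<T$. The zeroth-order bounds use invariant regions in the spirit of [6, 12].

Let $A=\max_{r\le R}(c+|v|)(0,r)$. By (H), every sufficiently large $R\ge2$ satisfies $2^{\theta m}A/\theta<R/(2T)$. Fix such an $R$ and put
$$D=\{(t,r):0\le t<T,\ 0\le r\le R-Rt/(2T)\}.$$

**Lemma 4.** *Backward characteristics from $D$ do not leave through its outer boundary, and $Z\le A(R/r)^{\theta m}$ in $D$.*

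*Proof.* Where $Z>0$, (2) gives
$$\partial_-\log(r^{\theta m}Z)=-\frac{\theta m}r\Big(c+\frac{\theta u^2}Z\Big)<0.$$
Where $Z=0$ we have $\partial_-Z<0$. Backward incoming characteristics never reach $r=0$, because $u-c<0$ there.

So the bound on $Z$ holds as long as $c-u<R/(2T)$ on the outer boundary. In turn, that bound gives $c-u\le Z/\theta\le2^{\theta m}A/\theta<R/(2T)$ there. The lemma follows by continuity in time. ∎

Choose $b\in(0,1)$ so small that $W,Z>0$ on $\{t=0,\ r\le b\}$. For Theorem 1 we also require $s<1/N$ and $K<1/2$ there.

Let $\Gamma$, given by $r=\Gamma(t)$, be the outgoing characteristic from $(0,b)$, followed while it stays in $D$. Let $D_e$ be the part of $D$ on or to the right of $\Gamma$, and let $D_i$ be the closure in $D$ of $D\setminus D_e$. Put
$$\Sigma=(\{0\}\times[0,b])\cup\Gamma .$$
Backward characteristics from $D_e$ stay in $D_e$. Those from a point of $D_i\setminus\Sigma$ with $r>0$ stay in $D_i$ for a short time.

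**Lemma 5.** *We have $W>0$ in $D_i$, and $\Gamma(t)\ge r_1$ for some $r_1>0$. In $D_e$, $|u|+c$ is bounded.*

*Proof.* An outgoing characteristic in $D_i$ starts on the axis or on $\{0\}\times[0,b]$, where $W>0$. If $W=0$, then $Z=2c>0$ and $\partial_+W>0$. So $W$ stays positive.

Energy flows into the unit ball only when $u(t,1)<0$. In that case $c+|v|=Z\le C$ at $r=1$. Hence the energy in the unit ball is bounded, and so is $\int_0^1\rho^\gamma r^mdr$. The mass inside $\Gamma$ increases, since its derivative is $\Gamma^m\rho c$. If $\Gamma(t)\le1$, Hölder's inequality therefore gives
$$0<\int_0^b\rho(0,r)r^mdr\le C\,\Gamma(t)^{d(1-1/\gamma)} .$$
This proves $\Gamma\ge r_1$.

Now $Z\le C$ in $D_e$ by Lemma 4. Since $\partial_+W\le0$ when $W\ge Z$, also $W\le C$ there. Finally $W+Z>0$, so both are bounded below. ∎

**Proof of Theorem 2.** The inequality $u>-c/\theta$ is $W>0$, which holds for $r\le r_1$ by Lemma 5. Any almost-everywhere limit of the rescalings thus satisfies $\hat c+\theta\hat u\ge0$. A hollow-sphere profile violates this on an interval to the right of $R_1$. ∎

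The next lemma treats regions away from the centre.

**Lemma 6.** *Let $\Omega\subset D\cap\{r\ge r_*\}$ be closed in $D$, with $r_*>0$ and $|u|+c\le c_1$ in $\Omega$. Suppose that every backward characteristic from $\Omega$ stays in $\Omega$ until it meets a set $\Omega_0\subset\Omega$ on which $1/c$ and $-Z_r$ are bounded above. Then $1/c$ and $-Z_r$ are bounded above in $\Omega$. The bounds depend only on $d,\gamma,T,r_*,c_1$ and the bounds on $\Omega_0$.*

*Proof.* Put $q=-Z_r$ and $l=1+\log(c_1/c)$. By (3) and (4),
$$\partial_-q=-Nq^2+\Big(nq-\frac{mW}{2r}\Big)\partial_-\log c+O(1+|q|).$$
Define
$$Y=c^{-n}q-\frac m{2r}\int_c^{c_1}(2x-Z)x^{-n-1}dx=c^{-n}\big(q+O(l)\big).$$
The terms in $\partial_-\log c$ cancel in $\partial_-Y$, so $\partial_-Y\le Cc^{-n}l$.

Let $\underline c(t)$ be the minimum of $c$ in $\Omega$ up to time $t$, and $\underline l(t)$ the corresponding value of $l$. Integrating from $\Omega_0$ gives
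$$c^{-n}q\le C\,\underline c(t)^{-n}\,\underline l(t).\tag{9}$$
At a point where $c=\underline c(t)$, it follows that $\partial_+l=q+mv/r\le C_1l$.

Take $l_0>\sup_{\Omega_0}l$. At a first point with $l=l_0e^{2C_1t}$ we would have $c=\underline c(t)$ and $\partial_+l\ge2C_1l$, a contradiction. So $l$ is bounded, and (9) then bounds $q$ above. ∎

Applying Lemma 6 to $D_e$ gives
$$|u|+c+1/c\le C,\qquad -Z_r\le C\qquad\text{on }\Gamma.\tag{10}$$

## 4. Proof of Theorem 1

From now through Section 5, $d\in\{2,3\}$ and $0\le n\le2$. Put
$$a=\tfrac12(n^2+5n+2),\qquad \varepsilon_0=1.54+3.6n+2.5n^2+0.6n^3,$$
$$p_*(s)=\tfrac12-\tfrac12(n+2)s-a\Phi(s),\qquad \psi(K)=(2+\delta)(1-2K)+\tfrac12K^2 .$$
By (5) and (6),
$$p=p_*(s)+(K-\tfrac12)h^n.$$
Note that $\psi>0$ on $[0,0.51]$. We need two elementary lemmas, proved in Section 5.

**Lemma 7.** *If $-\frac12<s\le\frac1N$ and $0\le K\le0.51$, with $p$ given by (6), then*
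$$G(p,s)+\psi(K)Nsh^{n+1}\le0 .$$

**Lemma 8.** *(i) We have $p_*(3)+\varepsilon_0<-18N/7$ and $p_*(1/N)<-2/(N+2)$.*

*(ii) The quantity*
$$E=G(p_*(s)+\varepsilon,s)+\tfrac54\varepsilon L(s)$$
*is negative if $-\frac12<s\le3$ and $\varepsilon\ge0$. It is also negative if $s\ge3$ and $\varepsilon\ge\varepsilon_0(h/4)^{n+5/4}$.*

The right-hand sides in (i) are the values of $-2Ns^2/(1+2s)$ at $s=3$ and $s=1/N$; compare (8).

### Step 1. An invariant region

Define $\omega_0$ by $4^n\omega_0^{5/4}=\varepsilon_0$. For $\Lambda>0$ put $\omega=\Lambda r/Z$ and $\Lambda_1=7\Lambda/\omega_0$. We claim that, for large $\Lambda$, the following subsets of $D_i$ are empty:
$$B_1=\{Z>0,\ K\ge\tfrac12+\omega^{5/4}\},\qquad B_2=\{W\ge7Z,\ W\ge\Lambda_1r\}.$$

Since $h>1/2$, (6) gives
$$K\le4p_++2Nh\le C\,\frac{r(-Z_r)_++c}Z.\tag{11}$$
By (10), (11) and the choice of $b$, we can fix $\Lambda$ so large that neither set meets $\Sigma$. Neither set meets the axis, where $K=0$ and $W=Z>0$. Because $5/4>1$, (11) also shows that $B_1$ cannot accumulate at a point of $D_i$ with $Z=0$. So both sets are closed in $D_i$.

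Suppose their union is nonempty, and take a point of it with the smallest time coordinate. If $Z>0$ there, then $K\le\frac12+\omega^{5/4}$ by continuity.

*Suppose the point lies in $B_2$.* Then $v>0$, so $\partial_+(W/r)<0$. If $W>7Z$, earlier points on the outgoing characteristic lie in $B_2$, which is impossible. If $W=7Z$, then $s=3$ and $\omega\le\omega_0$. Thus
$$p\le p_*(3)+\varepsilon_0<-18N/7 .$$
By (8), $\partial_+(W/Z)<0$, and again earlier points lie in $B_2$.

*Suppose the point lies in $B_1\setminus B_2$.* Then $p=p_*(s)+\varepsilon$ with $\varepsilon=h^n\omega^{5/4}$. If $s\ge3$, then $W<\Lambda_1r$, so
$$\omega\ge\omega_0\frac{1+2s}7\ge\omega_0\frac h4,\qquad\text{and hence}\qquad \varepsilon\ge\varepsilon_0(h/4)^{n+5/4}.$$
So Lemma 8(ii) applies for every value of $s$, and (7) gives
$$\partial_-\big(K-\omega^{5/4}\big)=\frac{mZ}{2r}h^{-n}E<0 .$$
Earlier points on the incoming characteristic then lie in $B_1$. This contradiction proves the claim.

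### Step 2. A better Mach number bound

We claim that for large $M$ the set
$$B_3=\{W\ge(1+2/N)Z,\ W\ge Mr\}\subset D_i$$
is empty. It misses the axis, and it misses $\Sigma$ if $M$ is large.

At a point of $B_3$ with $s=1/N$ we have $\omega\le3\Lambda/M$. Since $B_1$ is empty, Lemma 8(i) and (8) give $\partial_+(W/Z)<0$ there when $M$ is large. The argument used for $B_2$ now shows that $B_3$ has no earliest point, so it is empty.

We also take $M$ so large that $(\Lambda/M)^{5/4}\le0.01$. Using $W>0$ and $W+Z>0$, we obtain in $D_i$:
$$Z\ge Mr\ \Longrightarrow\ -\tfrac12<s<\tfrac1N,\quad K<0.51;\tag{12}$$
$$Z\le2Mr\ \Longrightarrow\ 0<W\le6Mr,\quad Z>-Mr.\tag{13}$$

### Step 3. A maximum principle

Put $\widetilde Z=Z+2Mr$. By (13), $\widetilde Z\ge\max(Z,Mr)>0$. In this step the constants in $O(\cdot)$ depend only on $d$ and $\gamma$.

Where $Z\le2Mr$, equations (2) and (13) give
$$\partial_-\log\widetilde Z=O(M),\qquad \partial_-\frac Z{Mr}=O(M).\tag{14}$$
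Where $Z\ge Mr$, equations (7) and (12) give $\partial_-(r/Z)=-mL/2=O(1)$, so
$$\partial_-\log(\widetilde Z/Z)=O(M).\tag{15}$$

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define
$$F(K)=\int_0^K\frac{2\,dx}{N\psi(x)},\qquad V=\chi\Big(\frac Z{Mr}\Big)F(K_+)-\log\widetilde Z .$$
The first term of $V$ is read as $0$ where $Z\le Mr$ or $r=0$. By (12) it is continuous, bounded and nonnegative on $D_i$. Also $\sup_\Sigma V<\infty$.

We claim that, for a large constant $C_2$,
$$V<1+\sup_\Sigma V+C_2Mt\qquad\text{in }D_i.\tag{16}$$
Suppose not, and take an earliest point of equality. Let $U\le V$ be any function that agrees with $V$ at this point. Its derivative there along the axis (if $r=0$), or along either characteristic (if $r>0$), is at least $C_2M$ whenever it exists. We contradict this in four cases. In the first three we use $U=-\log\widetilde Z$.

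1. *$r=0$.* The function $U$ has a spatial maximum here, so $0\le\widetilde Z_r=2M-v_r$. Hence $\partial_tU=-\partial_t\log c=d\,v_r\le2dM$.

2. *$r>0$ and $Z\le Mr$.* Then $\partial_-U=O(M)$ by (14).

3. *$r>0$, $Z>Mr$ and $K\le0$.* Then $p+Ns=Kh^n-N^2\Phi\le0$, so $\partial_+Z\ge0$ by (8). By (12), $\partial_+U\le2M|u+c|/\widetilde Z=O(M)$.

4. *$r>0$, $Z>Mr$ and $K>0$.* By (7), (12) and Lemma 7,
$$\partial_-\big(F(K)-\log Z\big)=\frac{mZh^{-n}}{rN\psi(K)}\Big(G+\psi(K)Nsh^{n+1}\Big)\le0 .$$
Now
$$\partial_-V=\chi\,\partial_-(F-\log Z)+F\,\partial_-\chi-(1-\chi)\partial_-\log\widetilde Z-\chi\,\partial_-\log(\widetilde Z/Z),$$
which is at most $O(M)$ by (14) and (15).

Each case is impossible when $C_2$ is large. This proves (16).

### Step 4. Conclusion

By (16), $Z+2Mr\ge z_*>0$ in $D_i$. Let $r_0=\min(r_1,z_*/(4M))$. For $r\le r_0$ we have $Z\ge z_*/2\ge Mr$, and therefore
$$c=\tfrac12(W+Z)\ge z_*/4 .$$
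The bounds (1) follow from (12) and (6).

In $\Omega=D\cap\{r\ge r_0\}$, $Z$ is bounded above by Lemma 4. So is $W$, because $W\le3Z$ on $r=r_0$ and $\partial_+W\le0$ when $W\ge Z$. Apply Lemma 6, with $\Omega_0$ the part of $\Omega$ where $t=0$ or $r=r_0$. It bounds $c$ below for $r\le R/2$, and $R$ can be arbitrarily large.

Finally, suppose the data are bounded as in the last assertion, and keep $r_0$ fixed. Lemma 4, applied with $\max(R,2r)$ in place of $R$, bounds $Z$ above uniformly on $\{r\ge r_0\}$. The bounds in the previous paragraph are then uniform as $D$ is enlarged. ∎

## 5. Proof of Lemmas 7 and 8

Write $\Phi=\kappa s^2/2$, where
$$\kappa(s)=2\int_0^1(1-x)(1+sx)^{n-2}dx .$$
The function $\kappa$ is positive and nonincreasing, with $\kappa(0)=1$. We use three bounds:
$$\kappa\ge\tfrac9{16}\quad(s\le1),\qquad \kappa\le\tfrac4{n+2}\quad(s\ge-\tfrac12),\tag{17}$$
$$\Phi(3)\ge1.613\,(1+0.4n+0.08n^2).\tag{18}$$

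The first follows from Jensen's inequality, $\kappa\ge(1+s/3)^{n-2}$.

For the second, let $s<0$. Then $\Phi'/s\ge\kappa$, so $h\Phi'=n\Phi+s$ gives $\kappa\,(h-ns/2)\le1$. Moreover $h-ns/2\ge(n+2)/4$.

For (18), note that $\Phi(3)=\int_1^4x^n\,d\nu$ with $d\nu=(4-x)x^{-2}dx$. The mass of $\nu$ is $3-\log4=1.6137\ldots$, and
$$\int\log x\,d\nu=3-\log4-\tfrac12(\log4)^2=0.652\ldots$$
Jensen's inequality gives $\Phi(3)\ge1.613\,e^{0.4n}$.

### 5.1. An identity, and Lemma 7

Substitute $p=Kh^n-Ns-N^2\Phi$ into $G$, and use the first identity of (5) in the terms free of $K$. The result is
$$G+(2+\delta)(1-2K)Nsh^{n+1}=Ns^2(f_0+\delta f_1)-Kh^n(g_0+\delta g_1)-K^2h^{2n},\tag{19}$$
where
$$\begin{aligned}f_0&=-N+(4n+2)s-2a\kappa s+(n-1)(2n+1)\kappa s^2-\tfrac14N^3\kappa^2s^2,\\ f_1&=-N+ns+\tfrac12\kappa\big(N-n(n+3)s+n(n-1)s^2\big),\\ g_0&=(6n+2-N^2\kappa)s^2,\qquad g_1=1+2s+2Ns^2 .\end{aligned}$$
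By (17), $N^2\kappa\le4n+2$. Hence $g_0\ge2ns^2$, and clearly $g_1>0$. We claim that
$$f_0+\delta f_1\le0\qquad\text{for }-\tfrac12<s\le\tfrac1N.\tag{20}$$

Let $0\le s\le1/N$. Then $\frac12\le\kappa\le1$ and $(n-1)(2n+1)s\le n^2+n=2a-(4n+2)$. So
$$f_0\le-N+(4n+2)(1-\kappa)s\le-N+\frac{2n+1}N\le0,\qquad f_1\le-\frac N2+\frac nN\le0 .$$

Let $s=-y$ with $0\le y\le\frac12$. Both $f_0$ and $f_1$ are nondecreasing in $\kappa\in[0,4/(n+2)]$. For $f_0$ this is because
$$\partial_\kappa f_0=y\big[2a+(n-1)(2n+1)y-\tfrac12N^3\kappa y\big]\ge y(2a-1-N^2)=3ny .$$
So we may put $\kappa=4/(n+2)$, which gives
$$\begin{aligned}(n+2)f_0&\le-N(n+2)+n\big[10y-4(2-n)y^2\big]+\Big[4y-\Big(8-\frac4{n+2}\Big)y^2\Big]\\&\le-N(n+2)+n(n+3)+\tfrac23=-\tfrac43,\\ (n+2)f_1&\le n\big[-N+(n+4)y+2(n-1)y^2\big]\le\tfrac n2\le1 .\end{aligned}$$
This proves (20).

Finally, $\frac12Nsh^{n+1}\le h^{2n}$ for $s\le1/N$. Lemma 7 now follows from (19) and (20). ∎

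### 5.2. Lemma 8(i)

By (18),
$$-p_*(3)-\frac{18N}7=a\Phi(3)-\frac{1+15n}{14}\ge1.613\,(1+2.9n+1.58n^2+0.4n^3)-\frac{1+15n}{14}>\varepsilon_0 .$$
Next, $p_*(1/N)=-(N+a\kappa)/(2N^2)$, and $\kappa\ge9/16$ gives
$$32\big[(N+2)(N+a\kappa)-4N^2\big]\ge n(3n-4)^2+9n+22>0 .$$

### 5.3. Lemma 8(ii) for $s\le0$

Write $s=-y$, $\varepsilon=eh^n$ and $K=\frac12+e$, so that $K^2=(e-\frac12)^2+2e$. By (19) and (20),
$$h^{-n}E\le-h^n(e-\tfrac12)^2-e\,g_2-\tfrac12g_0+\delta\big[\tfrac14(1+2ny)e-\tfrac12g_1\big],$$
where
$$g_2=2h^n+g_0-4Nsh-\tfrac54L_0=\tfrac34+\tfrac12(3-n)y+\big(2n+\tfrac12-(3n+1)\kappa\big)y^2 .$$
By (17), $(3n+1)\kappa\le2n+4$. Hence $g_2\ge\frac34+\frac12y-\frac72y^2\ge\frac18$. This settles $\delta=0$.

For $\delta=1$, use $h^n\ge\frac14$ and the inequality $-\frac14(e-\frac12)^2+\alpha e\le\frac\alpha2+\alpha^2$, with $\alpha=\frac14(1+2ny)$. Since $\frac12(g_0+g_1)\ge\frac12-y+(2n+1)y^2$, we obtain
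$$h^{-n}E\le-\tfrac5{16}+\big(1+\tfrac n2\big)y-\big(2n+1-\tfrac{n^2}4\big)y^2\le-\tfrac1{16}-\Big(\tfrac12-\big(1+\tfrac n2\big)y\Big)^2<0 .$$

### 5.4. A reduction for $s\ge0$

Put $p=p_*+\varepsilon$ and
$$S=\tfrac54-\tfrac12Ns-(2n+\tfrac12)s^2\le\tfrac54 .$$
Then
$$E=-p^2+Sp+2Ns(2s^2-1)-\tfrac54p_*L_0+\delta J,\tag{21}$$
where $J=\frac14(1-2ns)(p-5p_*)-2Nsh$. We claim that
$$J\le\tfrac14(p-\tfrac52)_+ .\tag{22}$$

If $1-2ns\le0$, then $p-5p_*\ge-4p_*\ge-2$, so $J\le ns-2Nsh\le0$.

If $0<1-2ns\le1$, then (22) follows from
$$0\le\tfrac58-\tfrac54p_*\le\tfrac58(n+2)s+\tfrac58as^2\le2Nsh .$$

### 5.5. Lemma 8(ii) for $0\le s\le3$

By (22), $-p^2+Sp+\delta J\le S^2/4$. Put $\beta=a\kappa/2$. Expanding (21) gives
$$\begin{aligned}E\le{}&-\tfrac{15}{64}+\tfrac{3-7n}{16}s-\big(\tfrac32+\tfrac{39}8n+\tfrac{19}{16}n^2\big)s^2\\&+\big(\tfrac{13}8+\tfrac{27}8n+\tfrac12n^2\big)s^3+\big(n+\tfrac14\big)^2s^4+\tfrac54\beta s^2L_0 .\end{aligned}$$

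If $L_0\ge0$, then $s\le\frac12$ and $\beta L_0\le a/2$. Using $s^3\le s^2/2$ and $s^4\le s^2/4$, we get
$$E\le-\tfrac{15}{64}+\tfrac3{32}-\big(\tfrac3{64}+\tfrac32n+\tfrac38n^2\big)s^2<0 .$$

If $L_0\le0$, we use $\beta\ge a\Phi(3)/9\ge\frac16+\frac n2+\frac{n^2}4$, which follows from (18). This gives
$$\begin{aligned}E\le-\frac{15}{64}+\frac{3s}{16}-s^2\Big[&\frac{62-58s+17s^2}{48}+n\,\frac{102-41s+18s^2}{24}\\&+n^2\,\frac{7+11s-3s^2}8+\frac{5n^3s}8\Big].\end{aligned}$$
The first term in the bracket is at least $\frac14$, and the others are nonnegative on $[0,3]$. Hence $E\le-\frac{15}{64}+\frac9{256}<0$.

### 5.6. Lemma 8(ii) for $s\ge3$

Put $P=-p_*$, $z=h/4\ge1$ and $Q=(2n+\frac12)\varepsilon_0$. By (22), $-p^2+\delta J\le0$. So (21) gives
$$E\le S\varepsilon+H(s),\qquad H(s)=2s\big[N(2s^2-1)-(N-(n-1)s)P\big].$$
Here $S\le-(2n+\frac12)s^2$, so $S\varepsilon\le-Qz^{n+5/4}s^2$.

The last identity in (5) yields
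$$\frac{H(s)}{s^2}=1-n+2a\int_1^hx^{n-1}dx-2N\,\frac{P+1}s .$$
The function $(P+1)/s$ increases for $s\ge3$, because
$$sP'-P-1=a\int_0^sx(1+x)^{n-2}dx-\tfrac12\ge\log4-\tfrac54>0 .$$
Therefore
$$\frac{H(s)}{s^2}\le\frac{H(3)}9+2a\,4^nz^n\log z.\tag{23}$$

We bound both coefficients in terms of $Q$. By part (i), $P(3)\ge\varepsilon_0+18N/7$, so
$$\frac{H(3)}9-\frac Q2\le\frac2{21}N(47+36n)-\frac{35-4n}{12}\,\varepsilon_0<0 .$$
The last inequality holds because
$$(35-4n)\varepsilon_0\ge53.9+119n+73n^2>\tfrac87(47+83n+36n^2).$$

Next, $4^n\le1+\frac32n+n^2+n^3$ on $[0,2]$. Indeed, the power series shows that $(4^n-1-\frac32n-n^2)/n^3$ is increasing, and it equals $1$ at $n=2$. Hence
$$(4n+1)\varepsilon_0-\tfrac32a\,4^n\ge9n^2+4n^3-2.1n^4-0.75n^5\ge0,$$
that is, $a\,4^n\le\frac43Q$.

Inserting these bounds in (23),
$$E\le-Qs^2z^n\Big(z^{5/4}-\tfrac83\log z-\tfrac12\Big).$$
This is negative, since the minimum of $z^{5/4}-\frac83\log z$ is $\frac{32}{15}(1-\log\frac{32}{15})=0.516\ldots$ Lemma 8 is proved. ∎

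## 6. Proof of Theorem 3

Let $\ell=1/\theta$. We look for a self-similar solution
$$v=\frac{r\,y(\xi)}{\lambda(T-t)},\qquad c=\frac{r\,\sigma(\xi)}{\lambda(T-t)},\qquad \xi=\log\frac r{(T-t)^{1/\lambda}},$$
with $0<\lambda<1$, the range proposed in [8]. The equations reduce to Guderley's system
$$\Delta\,y'=-F_1,\qquad \Delta\,\sigma'=-F_2,$$
where
$$\begin{aligned}\Delta&=(1+\ell y)^2-\sigma^2,\\ F_1&=y(1+\ell y)(\lambda+\ell y)-(dy-1+\lambda)\sigma^2,\\ F_2&=\sigma\big[\ell(\ell+d-1)y^2+(\ell+d+\ell\lambda-\lambda)y+\lambda-\sigma^2\big].\end{aligned}$$
These satisfy
$$(1+\ell y)F_2+\sigma F_1=\sigma\big(\lambda+(\ell+d)y\big)\Delta.\tag{24}$$

We use the orbits of the polynomial system $(\dot y,\dot\sigma)=(F_1,F_2)$, with $\dot\xi=-\Delta$. We perturb from the following parameter values:

- in case (a), $\lambda=1$ with $\ell$ fixed, and we put $y_0=0$;
- in case (b), $\lambda=\ell=0$, and we put $y_0=1/3$.

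At these values the line $y=y_0$ is invariant. On it, $\dot\sigma=\sigma(1-\sigma^2)$ and $\Delta=1-\sigma^2$. The point $(y_0,1)$ is a stable node, with eigenvalue $-2$ along the line. The other eigenvalue is $1-d$ in case (a) and $-3$ in case (b). So in both cases the line is the slow direction.

Now take nearby parameters with $0<\lambda<1$ and $\ell>0$. The node persists, and by (24) it stays on $\{\Delta=0\}$. Choose a small double cone about the slow direction that meets $\{\Delta=0\}$ only at the node. Each half of it is forward invariant, uniformly for nearby parameters. Orbits in it converge to the node tangentially to the slow direction.

**The inner orbit.** Use $\eta=\sigma^{-2}$ and divide the vector field by $\sigma^2$. The point $(y,\eta)=((1-\lambda)/d,0)$ is a saddle with eigenvalues $-d$ and $2$. Its unstable manifold is an analytic graph over $\eta$, and it depends continuously on the parameters. At the unperturbed values it is $y=y_0$. For nearby values it therefore stays in $\{\Delta<0\}$ and enters the upper half of the cone.

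Along this orbit, $d\eta/d\xi=2\eta+O(\eta^2)$ is analytic in $\eta$ near $0$. So $y$ and $e^\xi\sigma$ are analytic functions of $e^{2\xi}$ near $0$, and $e^\xi\sigma$ has a positive limit. The flow is thus smooth at $r=0$, with
$$c(t,0)=C\,(T-t)^{1/\lambda-1},\qquad C>0.\tag{25}$$

**The outer orbit.** Take the orbit through $(y_0,\frac1{10})$. By continuous dependence, its forward part stays in $\{\Delta>0\}$ and enters the lower half of the cone. We check that its backward part stays in $\{\Delta>0\}$ and tends to $(0,0)$.

In case (a) this holds at $\lambda=1$. It persists because the origin is a hyperbolic source.

In case (b), consider the triangle $0<\sigma\le y$, $y+\sigma\le\frac12$. It contains the starting point and lies in $\{\Delta>0\}$. There
$$\frac{F_2}\sigma-\frac{F_1}y\ge2y-\sigma^2-\frac{\sigma^2}y>0,\qquad F_1+F_2\ge\lambda y+\sigma(2y-3y\sigma-\sigma^2)\ge\lambda y .$$
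So the triangle is backward invariant, and backward orbits in it tend to the origin.

The linearization at the origin is $\lambda\,\mathrm{Id}$. Hence $\xi\to+\infty$ along the backward orbit, $e^{\lambda\xi}y$ is bounded, and $e^{\lambda\xi}\sigma$ has a positive limit. At $t=0$ this gives $u=O(r^{1-\lambda})$ and $c\sim Cr^{1-\lambda}$ as $r\to\infty$.

**Gluing.** Let $\Theta>1$ be the ratio of the eigenvalues at the node. It is close to $(d-1)/2$ in case (a) and to $3/2$ in case (b).

By the Poincaré–Dulac theorem there are analytic coordinates $(x_1,x_2)$ near the node in which every orbit tangent to the slow direction has the form
$$x_2=|x_1|^\Theta\big(C+C'\log|x_1|\big).$$
Our two orbits arrive from opposite sides. Together with the node they therefore form a $C^k$ curve for every integer $1\le k<\Theta$.

On this curve $\Delta$ and $F_2$ have simple zeros at the node. So $d\xi/d\sigma=-\Delta/F_2$ extends across it as a nonzero $C^{k-1}$ function. We obtain a $C^k$ solution $(y,\sigma)$ for all $\xi\in\mathbb R$, with $\sigma>0$.

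The resulting flow is a classical radial solution on $[0,T)$. Its asymptotics give (H) and $\inf\rho(0,\cdot)>0$. By (25), $\rho(t,0)\to0$ as $t\uparrow T$. ∎
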